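\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx,paralist}
\usepackage[text={6.45in,8.95in}]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{reminder}[1]{\smallskip\noindent{\bf Reminder of #1 }\em}{\smallskip}

\def\ACC{{\sf ACC}}\def\AC{{\sf AC}}\def\THR{{\sf THR}}\def\ETHR{{\sf ETHR}}
\def\SYM{{\sf SYM}}\def\SUM{{\sf SUM}}\def\NP{{\sf NP}}\def\NQP{{\sf NQP}}
\def\NTIME{{\sf NTIME}}\def\ENP{{\sf E}^{\sf NP}}\def\C{{\cal C}}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\F{{\mathbb F}}
\def\eps{\varepsilon}\def\poly{{\rm poly}}

\title{Lower bounds for the zero patterns of sparse linear combinations:\\ exact thresholds, ReLUs, and ACC circuits}
\author{Claude}
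\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A real linear combination $L$ of simple functions can describe a Boolean function $f$ in a very weak sense: $L$ is nonzero exactly where $f$ is $1$, and its nonzero values are arbitrary. Williams (CCC 2018) proved lower bounds when $L$ must equal $f$. Vyas and Williams (2020) allowed other nonzero values, but only polynomially bounded integer coefficients. We remove both restrictions. Writing $\NQP=\NTIME[n^{\poly(\log n)}]$, we show unconditionally:
\begin{itemize}
\item $\NQP$ does not have polynomial-size depth-two exact threshold circuits ($\ETHR\circ\ETHR$) with unrestricted weights. This class was singled out by Hansen and Podolskii in 2010. To our knowledge, no super-polynomial lower bound against it was known even for ${\sf NEXP}$.
\item The same holds for $\ETHR\circ\ACC\circ\THR$, and at every fixed quasi-polynomial size. In particular it holds for the zero patterns of sums of ReLU gates and of low-degree polynomials over a fixed prime field.
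\item For each depth and modulus, $\ENP$ requires such circuits of size $2^{n^{\Omega(1)}}$.
\end{itemize}
The main step is a nondeterministic method for certifying that a linear combination has no zeros. It uses the recent data structure of Alman and Vassilevska Williams for thin matrix products, and applies the assumed circuit upper bound a second time, to that data structure.
\end{abstract}

\section{Introduction}

Let $\C$ be a class of simple functions on $\{0,1\}^n$. Williams~\cite{Wil18} studied the class $\SUM\circ\C$ of Boolean functions that equal a short real linear combination $L=\sum_i\alpha_iC_i$ with $C_i\in\C$. He proved lower bounds for thresholds, ReLU gates, low-degree polynomials and, most generally, $\ACC\circ\THR$ circuits. What happens if we prescribe only where $L$ vanishes? Say that $L$ \emph{supports} $f$ if for all $z$,
\[L(z)\neq0\iff f(z)=1.\]
An exact representation of $f$ certainly supports $f$. In circuit language, testing whether $L(z)=0$ is an \emph{exact threshold gate}, so the complements of the supported functions form the class $\ETHR\circ\C$. Throughout this paper the coefficients $\alpha_i$ are arbitrary real numbers.

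\paragraph{Sums of ACC Circuits.} Theorem~1.6 of~\cite{Wil18} says that $\NQP$ has no polynomial-size $\SUM\circ\ACC\circ\THR$ circuits. Later work relaxed the requirement $L=f$ in several ways. Chen and Williams~\cite{CW19} allowed $L$ to approximate $f$ pointwise. Chen and Ren~\cite{CR20} and Chen, Lyu and Williams~\cite{CLW20} treated approximation on average, and majority gates at the top. Closest to our work, Vyas and Williams~\cite{VW20} proved lower bounds against $\ETHR\circ\ACC\circ\THR$ circuits whose top gate has polynomially bounded integer weights. All of these arguments need control over the magnitudes of the values of $L$. Our main theorem needs none.

\begin{theorem}\label{main}
For every $a\geq1$ there is an $f\in\NQP$ with the following property. For all $d$ and $m$ there are infinitely many $n$ such that, on $n$-bit inputs, neither $f$ nor its complement has an $\ETHR\circ\AC^0_d[m]\circ\THR$ circuit of size $2^{(\log n)^a}$.
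\end{theorem}

\begin{theorem}\label{enp}
For all $d$ and $m$ there are $\delta>0$ and $f\in\ENP$ such that, for infinitely many $n$, neither $f$ nor its complement has an $\ETHR\circ\AC^0_d[m]\circ\THR$ circuit of size $2^{n^\delta}$ on $n$-bit inputs.
\end{theorem}

\paragraph{Depth-Two Exact Threshold Circuits.} Already the simplest case was open. Hansen and Podolskii~\cite{HP10} identified $\ETHR\circ\ETHR$ as a subclass of $\THR\circ\THR$ for which no strong lower bound was known, and raised the following question.

\smallskip{\narrower\noindent{\bf Problem:} \emph{Prove a super-polynomial lower bound against depth-two exact threshold circuits, with no restriction on the weights in either layer.}\par}\smallskip

The unconditional bounds we know of are fixed polynomials, inherited from $\THR\circ\THR$~\cite{KW16,CTW26}; see~\cite[Section 1.3]{Tom26} for a recent account. Stronger bounds were known to follow from unproved algorithms~\cite{Che18}, or from the Orthogonal Vectors Conjecture~\cite{Wil24}. Assuming a theorem from a recent preprint on tensor spectra, Tomar~\cite{Tom26} obtains exponential $\SUM\circ\THR$ lower bounds for explicit functions. That method needs the numerical values of the sum, and does not apply when only its zeros are given (see the discussion in~\cite{Ye26}). We solve the problem for functions in $\NQP$.

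\begin{corollary}\label{ethr}
For every $a$, some function in $\NQP$ has no $\ETHR\circ\ETHR$ or $\ETHR\circ\THR$ circuits of size $2^{(\log n)^a}$. For some $\delta>0$, a function in $\ENP$ has no such circuits of size $2^{n^\delta}$.
\end{corollary}

\paragraph{ReLU Networks and Low-Degree Polynomials.} The other classes of~\cite{Wil18} are covered as well. As there, an $\F_p$-polynomial is viewed as a function into $\{0,\ldots,p-1\}\subset\R$.

\begin{corollary}\label{relu}
For every $a$ there is an $f\in\NQP$ that is not supported by linear combinations of $2^{(\log n)^a}$ ReLU gates, nor, for any fixed prime $p$, by linear combinations of $2^{(\log n)^a}$ $\F_p$-polynomials of degree at most $(\log n)^a$. In particular, $f$ is not a quotient $L/L'$ of two such combinations with $L'$ nowhere zero.
\end{corollary}

\paragraph{What Is Not Improved.} Theorem~\ref{main} contains Theorem~1.6 of~\cite{Wil18} and the $\ACC\circ\THR$ lower bound of~\cite{VW20}, with the hard function in the same class. For \emph{exact} representations by thresholds, ReLUs and constant-degree polynomials, \cite{Wil18} also has fixed-polynomial bounds in $\NP$ and super-polynomial bounds in $\NTIME[n^{\omega(1)}]$, and for polynomials it has $2^{\Omega(n)}$ bounds in $\ENP$. We do not match those parameters in our stronger model.

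\subsection{Intuition}

We use the algorithmic method~\cite{Wil13}: assuming that witnesses have small representations, we decide a language in $\NTIME[2^n]$ too quickly. A witness $W$ on $r\approx n$ variables is guessed as two linear combinations $L_0,L_1$, where $L_b$ is meant to be nonzero exactly where $W=b$. We call this a \emph{label pair} for $W$. Two things must be verified.

The first is that the labels violate no clause. This is cheap. A violated clause makes a product of three squares positive, and the total of these products can be computed with a \#SAT algorithm, as in~\cite{Wil18,VW20}.

The second is that every position has a label at all, since $L_0=L_1=0$ passes the first test. So we must certify that $L=L_0+L_1$ has no zeros. Vyas and Williams estimate the number of nonzero values from a moment of $L$, which loses the ratio between the largest and smallest nonzero value. With unrestricted coefficients, that ratio can be exponential in the size of $L$.

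We proceed differently. Modulo a suitable small prime, $L$ is nonzero almost everywhere, and whether it is nonzero at $(x,y)$ can be read from entry $(x,y)$ of a thin matrix product~\cite{Wil14}. Alman and Vassilevska Williams~\cite{AV26} showed that the entries of a thin product can be recovered from a table that is smaller than the product. We use their idea in a range where the saving is modest and the number of probes is very small. For any constant $\gamma$, the table has $2^r/n^\gamma$ bits, and an entry depends on fewer than $n^{\eps}$ of them.

This does not yet give an algorithm, because there are still $2^r$ entries to inspect. The new step is to guess a label pair \emph{for the table}. The table is short enough that these labels can be checked position by position. Moreover, the claim that the entries are nonzero is now a list of local constraints on the table, which is a claim of the first, cheap kind. The outcome is the following theorem, which implies all the others (the terms are defined in Section~\ref{prelims}).

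\begin{theorem}\label{meta}
For all $d$ and $m$, there are $\delta>0$ and an exponential verifier $V$ such that for infinitely many $n$, $V(1^n,\cdot)$ accepts some witness, but accepts no witness having a label pair of size $2^{n^\delta}$ over $\AC^0_d[m]\circ\THR$.
\end{theorem}

\paragraph{Outline.} Section~\ref{prelims} collects definitions and the results we cite. Section~\ref{sec-meta} states the certification theorem and derives the lower bounds from it. Section~\ref{sec-thin} gives the table for thin matrix products, and Section~\ref{sec-cert} proves the certification theorem.

\section{Preliminaries}\label{prelims}

Logarithms are base two. Fix $d\geq1$ and $m\geq2$, and let $\C=\AC^0_d[m]\circ\THR$. These are depth-$d$ circuits of AND, OR, NOT and MOD$_m$ gates, above a layer of linear threshold gates that read the inputs. Constants are allowed, and size means the number of wires. A threshold gate on $\ell$ variables may be assumed to have integer weights of $O(\ell\log\ell)$ bits~\cite{MTT61}. A $\SYM\circ\C$ circuit is a symmetric function of $\C$-circuits. A \emph{projection} is a map between Boolean cubes in which every output bit is a constant, an input bit, or a negated input bit. Composing a $\C$-circuit with a projection gives a $\C$-circuit of no larger size.

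A \emph{sum} is an expression $L=\sum_i\alpha_iC_i$ with $\alpha_i\in\R$ and $C_i\in\C$. Its \emph{size} is the number of terms plus the total size of the $C_i$. Up to a constant factor in size, $f$ has an $\ETHR\circ\C$ circuit if and only if some sum supports $\neg f$.

A \emph{label pair of size $s$} for $W:\{0,1\}^\ell\to\{0,1\}$ consists of sums $L_0,L_1$ of size at most $s$ such that
\[L_b(z)\neq0\iff W(z)=b .\]
If a sum supports either the function $(z,b)\mapsto[W(z)=b]$ or its complement, then fixing $b$ in both ways gives a label pair for $W$. Label pairs can be guessed, because of the following standard fact.

\begin{proposition}\label{weights}
The coefficients of a sum of size $s$ can be replaced by integers of $O(s^2\log s)$ bits without changing its set of zeros.
\end{proposition}

\begin{proof}
Let $g(z)$ be the vector of values $C_i(z)$, and let $Z$ be the zero set. The coefficient vector $\alpha$ lies in the space of vectors orthogonal to $g(z)$ for all $z\in Z$. By Cramer's rule this space has an integer basis $b_1,\ldots,b_h$, with $h\le s$ and entries at most $s!$ in absolute value. For $z\notin Z$ the integers $\langle b_i,g(z)\rangle$ are not all zero, and are at most $H=s\cdot s!$ in absolute value. So $\sum_i(H+2)^ib_i$ is orthogonal to $g(z)$ exactly when $z\in Z$.
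\end{proof}

\paragraph{Algorithms for ACC With Thresholds.} We use three algorithms of Williams, which rest on the depth reduction of Beigel and Tarui~\cite{BT94}.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2, Lemmas 2.1 and 2.2]{Wil14}}]\label{acc}
There are $c\geq1$ and $\eps\in(0,1]$, depending only on $d$ and $m$, and deterministic algorithms for the following tasks on circuits with $\ell$ inputs, for all large $\ell$.
\begin{compactenum}
\item[(a)] Count the satisfying assignments of an AND of $\C$-circuits of total size at most $2^{\ell^\eps}$, in time $2^{\ell-\ell^\eps}$.
\item[(b)] Evaluate a $\SYM\circ\C$ circuit of size at most $2^{\ell^\eps}$ on all inputs, in time $2^\ell\ell^c$.
\item[(c)] Given a $\SYM\circ\C$ circuit $G$ of size at most $S$, where $S\geq\ell$ and $\ell$ is even, compute in time $2^{\ell/2+O((\log S)^c)}$ a number $D\leq2^{(\log S)^c}$, matrices $A\in\{0,1\}^{2^{\ell/2}\times D}$ and $B\in\{0,1\}^{D\times2^{\ell/2}}$, and a function $F:\{0,\ldots,D\}\to\{0,1\}$, such that $G(x,y)=F((AB)[x,y])$ for all $x,y\in\{0,1\}^{\ell/2}$.
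\end{compactenum}
\end{theorem}

The constants $c$ and $\eps$ keep this meaning for the rest of the paper.

\paragraph{Hard Languages and Their Witnesses.} Our algorithms run on random-access machines. Nondeterministic multitape machines simulate these with polylogarithmic overhead~\cite{GS89}. So by \v{Z}\'ak's hierarchy theorem~\cite{Zak83}, we can fix a unary language $U\in\NTIME[2^n]$ and a constant $\gamma_0$ such that no nondeterministic algorithm decides $U$ in time $O(2^n/n^{\gamma_0})$. We need only the following weak consequence of the PCP with projection queries.

\begin{theorem}[Ben-Sasson and Viola~\cite{BV14}]\label{pcp}
There are a constant $c_0$ and a polynomial-time algorithm that, given $1^n$ with $n$ large, outputs a number $r\leq n+c_0\log n$ and a list of clauses. Each clause consists of three projections $\pi_1,\pi_2,\pi_3:\{0,1\}^r\to\{0,1\}^r$ and three bits $b_1,b_2,b_3$. We have $1^n\in U$ if and only if there is a $W:\{0,1\}^r\to\{0,1\}$ such that, for every clause and every $z$, $W(\pi_i(z))=b_i$ for some $i$.
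\end{theorem}

By adding unused coordinates, we assume that $r$ is even and $r\geq n$.

An \emph{exponential verifier} is a deterministic algorithm $V(1^n,W)$ running in time $2^{O(n)}$. Its witness $W$ is the truth table of a Boolean function on $O(n)$ variables, and the number of variables is computable from $1^n$ in polynomial time. Finally, we need the easy witness lemma for $\NQP$.

\begin{theorem}[Murray and Williams~\cite{MW18}]\label{ewl}
Suppose that for some $a$, every language in $\NQP$ has fan-in-two circuits of size $2^{(\log n)^a}$. Then there is a $b\geq1$ with the following property. For every quasi-polynomial-time verifier, and every sufficiently long input $x$ on which it accepts some witness, it accepts a witness that is a prefix of the truth table of a circuit of size $2^{(\log|x|)^b}$.
\end{theorem}

\section{Meta-Theorem for Lower Bounds on Zero Patterns}\label{sec-meta}

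In this section and in Section~\ref{sec-cert}, $\delta\in(0,\eps/2]$ is a constant, $n$ is sufficiently large, and
\[s=2^{\lceil n^\delta\rceil}.\]
A sum is \emph{admissible} if it has size at most $2s$ and integer coefficients of at most $s^3$ bits. By Proposition~\ref{weights}, a label pair of size $s$ may be taken to be admissible. An admissible sum on $O(n)$ variables can be written down and evaluated in time $s^{O(1)}$, and its values have at most $s^4$ bits.

The first component is the Sum-Product computation of~\cite{Wil18}, here with many factors.

\begin{lemma}\label{sumprod}
Given $q\leq2n$ admissible sums $L_1,\ldots,L_q$ on $\ell$ variables, where $n/2\leq\ell\leq2n$, we can compute $\sum_z\prod_{i=1}^qL_i(z)$ in time $2^{\ell-(n/2)^\eps}s^{O(q)}$.
\end{lemma}

\begin{proof}
Expand the product into at most $(2s)^q$ terms. Each is an integer times an AND of $q$ circuits from $\C$, of total size $O(ns)\leq2^{\ell^\eps}$. Apply Theorem~\ref{acc}(a) to each term.
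\end{proof}

The second component is the certification theorem, which is proved in Section~\ref{sec-cert}.

\begin{theorem}\label{cert}
For every $\gamma\geq1$ there is a $\delta\in(0,\eps/2]$ such that the following holds for all even $r\in[n,2n]$. There is a deterministic $2^{O(n)}$-time algorithm that maps every nowhere-zero admissible sum $L$ on $r$ variables to a Boolean function $T_L$ on at most $r$ variables. There is also a nondeterministic algorithm ${\cal N}$, which takes $1^n$ and any admissible sum $L$ on $r$ variables and runs in time $2^r/n^\gamma$, such that:
\begin{compactenum}
\item If ${\cal N}$ accepts, then $L$ is nowhere zero.
\item If $L$ is nowhere zero and $T_L$ has a label pair of size $s$, then ${\cal N}$ accepts.
\end{compactenum}
\end{theorem}

\begin{reminder}{Theorem~\ref{meta}}
There are $\delta>0$ and an exponential verifier that, for infinitely many $n$, accepts some witness but none with a label pair of size $2^{n^\delta}$.
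\end{reminder}

\begin{proof}
Take $\delta$ from Theorem~\ref{cert} with $\gamma=c_0+\gamma_0$. Suppose the theorem fails for this $\delta$. Then for every exponential verifier and all large $n$, if some witness is accepted, so is a witness with a label pair of size $s$. We apply this to two verifiers.

The verifier $V_1$ accepts $W:\{0,1\}^r\to\{0,1\}$ if it satisfies the condition of Theorem~\ref{pcp}. The verifier $V_2$ reads a truth table on $r+1$ variables, and accepts if:
\begin{compactitem}
\item the second half begins with a description of an admissible label pair $(L_0,L_1)$ of size $s$, for some $W$ accepted by $V_1$; and
\item the first half begins with the truth table of $T_L$, where $L=L_0+L_1$.
\end{compactitem}
Exactly one member of a label pair is nonzero at each point, so $L$ is nowhere zero and $T_L$ is defined. Both verifiers run in time $2^{O(n)}$ by brute force.

Let $1^n\in U$ with $n$ large. Our assumption for $V_1$ shows that $V_2$ accepts some witness. Our assumption for $V_2$ then gives an accepted witness that has a label pair of size $s$. Fixing its leading variables to $0$ gives a label pair for the function $T_L$ that it contains. We conclude:
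\begin{quote}
$(*)$ If $1^n\in U$, then some $W$ accepted by $V_1$ has an admissible label pair $(L_0,L_1)$ of size $s$, such that $T_{L_0+L_1}$ also has a label pair of size $s$.
\end{quote}

Now consider the following algorithm for $U$. Guess admissible sums $L_0,L_1$ of size at most $s$. For each clause, use Lemma~\ref{sumprod} to check that
\begin{equation}\label{clause}
\sum_{z\in\{0,1\}^r}\ \prod_{i=1}^3L_{1-b_i}(\pi_i(z))^2=0 .
\end{equation}
Accept if these checks pass and ${\cal N}$ accepts $L_0+L_1$.

If $1^n\in U$, the pair in $(*)$ passes every check. Conversely, suppose the algorithm accepts. Then $L_0+L_1$ is nowhere zero, so for each $z$ we can choose a bit $W(z)$ with $L_{W(z)}(z)\neq0$. If this $W$ violated a clause at some $z$, the corresponding term of~\eqref{clause} would be positive. All terms are nonnegative, so this is impossible. Hence $1^n\in U$.

The running time is $2^{r-(n/2)^\eps}s^{O(1)}+2^r/n^\gamma=O(2^n/n^{\gamma_0})$. This contradicts the choice of $U$.
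\end{proof}

\subsection{Lower Bounds for NQP and for Exponential Time With an NP Oracle}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the theorem fails for some $a$. Then for every $f\in\NQP$ there are $d,m$ such that, at each large length $n$, a sum of size $O(2^{(\log n)^a})$ supports $f$ or $\neg f$. By Proposition~\ref{weights}, every language in $\NQP$ has fan-in-two circuits of size $2^{(\log n)^{a+1}}$ for large $n$. Let $b$ be given by Theorem~\ref{ewl}.

Next apply the supposition to the polynomial-time language of triples (circuit $C$, input $z$, bit $e$) with $C(z)=e$, and fix the resulting $d,m$. Hard-wiring $C$ shows that every fan-in-two circuit with at most $S$ gates and inputs has a label pair of size $2^{O((\log S)^a)}$. Take $\delta$ and $V$ from Theorem~\ref{meta} for these $d,m$.

Let $N=2^{\lceil n^{\delta/(2ab)}\rceil}$. Define a verifier $V'$ that, on input $1^n0^{N-n}$, runs $V(1^n,\cdot)$ on the appropriate prefix of its witness, and rejects inputs of any other form. Its running time $2^{O(n)}$ is quasi-polynomial in $N$. By Theorem~\ref{ewl}, for all large $n$, if $V$ accepts some witness then it accepts one computed by a circuit of size $2^{(\log N)^b}=2^{O(n^{\delta/(2a)})}$. That witness has a label pair of size $2^{O(n^{\delta/2})}\leq2^{n^\delta}$, contradicting Theorem~\ref{meta}.
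\end{proof}

\begin{proof}[Proof of Theorem~\ref{enp}]
Take $\delta$ and $V$ from Theorem~\ref{meta}. Let $W_n$ be the lexicographically first witness accepted by $V(1^n,\cdot)$, or the zero function if there is none. Prefix search finds $W_n$ in time $2^{O(n)}$ with an $\NP$ oracle. So the language $f=\{1^n0ze : W_n(z)=e\}$ is in $\ENP$. Suppose that at every large length $N$, $f$ or $\neg f$ had a circuit of size $2^{N^{\delta/2}}$. The relevant length is $N=O(n)$, so every $W_n$ with $n$ large would have a label pair of size $2^{n^\delta}$. This is a contradiction, and the theorem holds with exponent $\delta/2$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{ethr} and~\ref{relu}]
An exact threshold gate is the AND of two threshold gates. For a ReLU gate, let $g(x)=[\langle w,x\rangle+w_0\geq0]$. Then
\[\max\{0,\langle w,x\rangle+w_0\}=w_0\,g(x)+\sum_{i=1}^nw_i\,(x_i\wedge g(x)),\]
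which is a sum of size $O(n^2)$. An $\F_p$-polynomial $P$ of degree $\Delta$ equals $\sum_{e<p}e\cdot[P(x)=e]$, and each bracket is a MOD$_p$ of ANDs of size $n^{O(\Delta)}$. Now apply Theorem~\ref{main} with $a+2$ in place of $a$, and Theorem~\ref{enp} with a smaller $\delta$. Finally, if $f=L/L'$ then $L$ supports $f$.
\end{proof}

\section{Short Tables for Thin Matrix Products}\label{sec-thin}

The next lemma recovers each entry of a thin product $AB$ from a few numbers. Each of them depends only on $A$, depends only on $B$, or comes from a short common list. The construction is due to Alman and Vassilevska Williams~\cite{AV26}, who built on Coppersmith~\cite{Cop82} and an identity of Sch\"onhage~\cite{Sch81}. Their goal is a polynomial saving in time, while ours is a very small number of probes, so we give a full proof of the form we need.

\begin{lemma}\label{thin}
Let $1\leq j\leq k$ and $t\geq36k$ be integers. There are a power of two $K\leq5^t$ and index sets $\Gamma$ and $\Sigma$ with
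\[|\Gamma|=10^t,\qquad|\Sigma|\leq64k\,(18k/t)^j\,K^2,\]
for which the following holds. Matrices $A\in\{0,1\}^{K\times4^k}$ and $B\in\{0,1\}^{4^k\times K}$ determine $O(t)$-bit integers $\alpha_\tau(A)$ and $\beta_\tau(B)$ for $\tau\in\Gamma$, and $h_\sigma(A,B)$ for $\sigma\in\Sigma$, such that:
\begin{compactenum}
\item Every entry $(AB)[\xi,\eta]$ is a sum of at most $(10k)^j$ terms, each of the form $h_\sigma(A,B)$ or $\alpha_\tau(A)\beta_\tau(B)$. The indices of these terms depend only on $(\xi,\eta)$, and can be listed in time $(10k)^j\poly(t)$.
\item All the $\alpha_\tau(A)$ can be computed from $A$ in time $70^t\poly(t)$, and likewise for the $\beta_\tau(B)$. Given random access to these, all the $h_\sigma(A,B)$ can be computed in time $|\Sigma|\poly(t)$.
\end{compactenum}
\end{lemma}

\begin{proof}
\emph{The identity.} Take seven left variables: the \emph{outer} variables $x_1,x_2,x_3$ and the \emph{inner} variables $u_{ab}$ for $a,b\in[2]$. Take seven right variables $y_1,y_2,y_3$ and $v_{ab}$ in the same way. Extend $u$ and $v$ to $3\times3$ arrays by
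\[u_{3b}=-u_{1b}-u_{2b},\quad v_{a3}=-v_{a1}-v_{a2}\quad(a,b\in[2]),\qquad u_{a3}=v_{3b}=0\quad(a,b\in[3]).\]
Every column of $u$ and every row of $v$ sums to zero. Let $\Pi=\{0\}\cup[3]^2$, and define linear forms
\[\lambda_{ab}=x_a+u_{ab},\quad\mu_{ab}=y_b+v_{ab},\quad\lambda_0=-(x_1+x_2+x_3),\quad\mu_0=y_1+y_2+y_3.\]
In $\sum_{\pi\in\Pi}\lambda_\pi\mu_\pi$, the terms $x_ay_b$ cancel against $\lambda_0\mu_0$. The mixed terms $x_av_{ab}$ and $u_{ab}y_b$ cancel by the row and column sums. Therefore
\begin{equation}\label{schonhage}
\sum_{\pi\in\Pi}\lambda_\pi\mu_\pi=\sum_{a,b\in[2]}u_{ab}v_{ab}.
\end{equation}
Write $\lambda_\pi(e)\in\{0,\pm1\}$ for the coefficient of the variable $e$ in $\lambda_\pi$, and similarly $\mu_\pi(f)$.

\smallskip\emph{The encoding.} Let $M=\lfloor\binom tk^{1/2}\rfloor$, and let $K$ be the largest power of two not exceeding $M3^{t-k}$. Then
\begin{equation}\label{Ksize}
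K\leq5^t\qquad\text{and}\qquad K^2\geq\tfrac1{16}\tbinom tk9^{t-k}.
\end{equation}
Let $I_{\rho\rho'}$, for $\rho,\rho'\in[M]$, be the first $M^2$ subsets of $[t]$ of size $k$ in lexicographic order. After padding with zeros, index the rows of $A$ by pairs $(\rho,{\bf a})$ and the columns of $B$ by pairs $(\rho',{\bf b})$, where ${\bf a},{\bf b}\in[3]^{t-k}$. Index the inner dimension by ${\bf g}\in([2]^2)^k$.

Define $\hat A$ on words of $t$ left variables as follows. Suppose the inner letters of a word $e$ occupy exactly the positions $I_{\rho\rho'}$ and have subscripts ${\bf g}$, and its outer letters have subscripts ${\bf a}$. Then $\hat A(e)=A[(\rho,{\bf a}),{\bf g}]$. On all other words $\hat A$ is zero. Define $\hat B$ on words of right variables in the same way, with value $B[{\bf g},(\rho',{\bf b})]$. For $\tau\in\Gamma:=\Pi^t$, put
\[\alpha_\tau=\sum_e\hat A(e)\prod_{i=1}^t\lambda_{\tau_i}(e_i),\qquad\beta_\tau=\sum_f\hat B(f)\prod_{i=1}^t\mu_{\tau_i}(f_i).\]
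These are $10^t$ sums of $7^t$ terms each, which gives the stated time for computing them. For $\sigma\in(\Pi\cup\{*\})^t$, let $h_\sigma=\sum_\tau\alpha_\tau\beta_\tau$, where $\tau$ ranges over all ways to replace the stars of $\sigma$ by letters of $\Pi$. All of these integers have $O(t)$ bits.

\smallskip\emph{Every entry is some $h_\sigma$.} Let $\xi=(\rho,{\bf a})$, $\eta=(\rho',{\bf b})$ and $I=I_{\rho\rho'}$. Index the coordinates of ${\bf a}$ and ${\bf b}$ by $[t]\setminus I$, in order. Let $\sigma^0$ have a star at each $i\in I$, and the letter $(a_i,b_i)$ at each $i\notin I$. Then
\[h_{\sigma^0}=\sum_{e,f}\hat A(e)\hat B(f)\prod_{i\in I}\Big(\sum_{\pi\in\Pi}\lambda_\pi(e_i)\mu_\pi(f_i)\Big)\prod_{i\notin I}\lambda_{a_ib_i}(e_i)\,\mu_{a_ib_i}(f_i).\]
By~\eqref{schonhage}, the factor for $i\in I$ is $1$ if $e_i$ and $f_i$ are inner letters with the same subscript, and $0$ otherwise. Words in the supports of $\hat A$ and $\hat B$ have exactly $k$ inner letters. So in a nonzero term, every letter outside $I$ is outer. The factor for $i\notin I$ is then $1$ if $e_i=x_{a_i}$ and $f_i=y_{b_i}$, and $0$ otherwise. Hence $h_{\sigma^0}=\sum_{\bf g}A[\xi,{\bf g}]B[{\bf g},\eta]=(AB)[\xi,\eta]$.

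\smallskip\emph{The common list.} Call the letters $0$ and $*$ \emph{special}. Let $\Sigma$ consist of the words with at most $k-j$ special letters in which no star precedes a $0$. The number of such words with exactly $i$ special letters is $(i+1)n_i$, where $n_i=\binom ti9^{t-i}$. For $1\leq i\leq k$,
\[\frac{n_{i-1}}{n_i}=\frac{9i}{t-i+1}\leq\frac{18k}t\leq\frac12 .\]
So $|\Sigma|\leq2(k+1)(18k/t)^jn_k$, and~\eqref{Ksize} gives the claimed bound.

If $\sigma$ has no star then $h_\sigma=\alpha_\sigma\beta_\sigma$. Otherwise $h_\sigma$ is the sum of $h_{\sigma'}$ over the ten words $\sigma'$ obtained by replacing the \emph{first} star of $\sigma$ by a letter of $\Pi$. The set $\Sigma$ is closed under this replacement. We can therefore compute $h_\sigma$ for all $\sigma\in\Sigma$ in order of the number of stars, in time $\poly(t)$ each. This proves item~2.

For item~1, expand $h_{\sigma^0}$ repeatedly by the same rule. Stop at a word once $j$ stars have received nonzero letters, or when no star remains. In the first case the word lies in $\Sigma$, and in the second its value is $\alpha_\tau\beta_\tau$ for some $\tau\in\Gamma$. A final word is determined by the positions and values of its at most $j$ nonzero replacements. So there are at most $\sum_{i\leq j}\binom ki9^i\leq(10k)^j$ terms.
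\end{proof}

\section{Certifying That a Sum Has No Zeros}\label{sec-cert}

We now prove Theorem~\ref{cert}. Let $j\geq4$ be a constant, which will be chosen at the very end in terms of $\gamma,d,m$. Set
\[\delta=\frac{\eps}{4c(j+2)},\qquad k=\lceil n^{2c\delta}\rceil,\qquad t=\lfloor r/20\rfloor,\qquad w=2k+1,\qquad Q=2w(10k)^j.\]
For large $n$ we have $j\leq k\leq2n^{1/12}$ and $t\geq36k$. Also $Q=O(n^{2c\delta(j+1)})$, so
\begin{equation}\label{Qsmall}
Q\log s=O(n^{\eps/2}).
\end{equation}
In this section, \emph{the exponent in $n^{O(1)}$ never depends on $j$}, although the meaning of ``large $n$'' does.

Fix a constant $C$ such that evaluating $2n$ admissible sums at given points, and multiplying the results, takes time at most $s^C$. Put $\Lambda=s^{C+1}$ and $P=(s^4\Lambda)^2$. Call a prime $p\leq P$ \emph{good} for a list of integers if it divides at most a $1/\Lambda$ fraction of them.

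\begin{lemma}\label{prime}
Every list of nonzero integers of at most $s^4$ bits has a good prime.
\end{lemma}

\begin{proof}
The first $s^4\Lambda$ primes are at most $P$, and each integer in the list is divisible by at most $s^4$ of them. Now average over these primes.
\end{proof}

For an admissible sum $L$ and a prime $p\leq P$, let
\[G_{L,p}(z)=[L(z)\not\equiv0\bmod p].\]
Reduce each coefficient of $L$ to $\{0,\ldots,p-1\}$, and take that many copies of the corresponding circuit. This gives a $\SYM\circ\C$ circuit for $G_{L,p}$ of size $s^{O(1)}$. We first turn this circuit into a short table.

\begin{lemma}\label{table}
There are numbers $\ell,r'\in[r/2,r]$ with $2^\ell\leq2^rn^{2-j/2}$, and a partition of the $r$ coordinates, written $z=(v,\omega)$ with $v\in\{0,1\}^{r'}$, such that the following holds. From an admissible sum $L$ on $r$ variables and a prime $p\leq P$, we can compute a table $T_{L,p}:\{0,1\}^\ell\to\{0,1\}$ deterministically in time $2^rn^{O(1)-j/2}$. For each $\omega$ there are projections $\pi_{\omega,1},\ldots,\pi_{\omega,Q}:\{0,1\}^{r'}\to\{0,1\}^\ell$ and a function $F_\omega:\{0,1\}^Q\to\{0,1\}$ such that for all $v$,
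\begin{equation}\label{local}
G_{L,p}(v,\omega)=F_\omega\big(T_{L,p}(\pi_{\omega,1}(v)),\ldots,T_{L,p}(\pi_{\omega,Q}(v))\big).
\end{equation}
Once the table has been built, we can find these projections, and evaluate $F_\omega$, in time $n^{O(1)}$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{acc}(c) to $G_{L,p}$, obtaining $A,B,F$ with inner dimension $2^{O(n^{c\delta})}\leq4^k$. Pad the inner dimension to $4^k$ with zeros. The entries of $AB$ are less than $2^w$, so it suffices to know them modulo $2^w$. Extend $F$ by zero to $\{0,\ldots,2^w-1\}$.

Take $K,\Gamma,\Sigma$ from Lemma~\ref{thin}. Write row indices as $x=(X,\xi)$ and column indices as $y=(Y,\eta)$, where $\xi$ and $\eta$ have $\log K$ bits. Let $v=(X,Y)$ and $\omega=(\xi,\eta)$, so that $r'=r-2\log K\geq0.76r$. Let $A_X$ be the block of $K$ rows with prefix $X$, and let $B_Y$ be the block of $K$ columns with prefix $Y$. Then $(AB)[x,y]=(A_XB_Y)[\xi,\eta]$. We store three arrays of bits:
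\begin{compactitem}
\item bit $i$ of $h_\sigma(A_X,B_Y)\bmod2^w$, at the address $(\langle\sigma,i\rangle,X,Y)$;
\item bit $i$ of $\alpha_\tau(A_X)\bmod2^w$, at the address $(\langle\tau,i\rangle,X)$;
\item bit $i$ of $\beta_\tau(B_Y)\bmod2^w$, at the address $(\langle\tau,i\rangle,Y)$.
\end{compactitem}
Here $\langle\sigma,i\rangle$ is the position of the pair in a sorted list of all such pairs, written with $\lceil\log(w|\Sigma|)\rceil$ bits, and similarly for $\langle\tau,i\rangle$. The first array has address length $\ell_0\geq r'$, and
\[2^{\ell_0}\leq2w|\Sigma|\cdot\frac{2^r}{K^2}\leq128wk\Big(\frac{18k}t\Big)^j2^r\leq2^rn^{1-j/2}.\]
The other two arrays have at most $2w10^t2^{r/2}\leq2^{0.7r}$ addresses, so we can pad their addresses with zeros to length $\ell_0$. Two more address bits select the array, and all unused addresses hold $0$. This defines $T_{L,p}$, with $\ell=\ell_0+2$.

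Computing $A,B,F$ takes time $2^{r/2+O(k)}$. The $\alpha_\tau$ and $\beta_\tau$ are computed once per block, in total time $2^{r/2}70^t\poly(t)\leq2^{0.9r}$. The $h_\sigma$ are computed for each pair of blocks, in total time $2^\ell n^{O(1)}$.

Fix $\omega$. By Lemma~\ref{thin}, the entry $(A_XB_Y)[\xi,\eta]\bmod2^w$ is determined by at most $Q$ bits of the table. Their labels $\langle\sigma,i\rangle$ and $\langle\tau,i\rangle$ depend only on $\omega$, so their addresses are projections of $v$. If there are fewer than $Q$ of them, repeat one. The function $F_\omega$ reassembles the entry from these bits and applies $F$. Since $Q\leq n$, the last claim follows.
\end{proof}

Next we show that labels for an explicitly known table can be checked in nearly linear time.

\begin{lemma}\label{labels}
Let $r/2\leq\ell\leq r$. There is a nondeterministic $2^\ell n^{O(1)}$-time algorithm that, given the truth table of $T:\{0,1\}^\ell\to\{0,1\}$ and admissible sums $R_0,R_1$, accepts if and only if $R_{T(u)}(u)\neq0$ for all $u$.
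\end{lemma}

\begin{proof}
Guess a prime $p'\leq P$, and evaluate $G_{R_0,p'}$ and $G_{R_1,p'}$ on all inputs by Theorem~\ref{acc}(b). This identifies the positions $u$ with $R_{T(u)}(u)\equiv0\bmod p'$. Reject if there are more than $2^\ell/\Lambda$ of them. Otherwise evaluate $R_{T(u)}(u)$ exactly at each one, in total time at most $2^\ell/s$, and accept if none of these values is zero. Acceptance clearly implies the condition. If the condition holds, Lemma~\ref{prime} supplies a successful guess.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cert}]
For a nowhere-zero admissible sum $L$, let $T_L=T_{L,p}$, where $p$ is the least good prime for the list of all values of $L$. This prime exists by Lemma~\ref{prime}, and brute force finds it in time $2^{O(n)}$. On input $L$, the algorithm ${\cal N}$ does the following.
\begin{enumerate}
\item Guess a prime $p\leq P$, and compute $T=T_{L,p}$ by Lemma~\ref{table}.
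\item Guess admissible sums $R_0,R_1$ on $\ell$ variables. Check by Lemma~\ref{labels} that $R_{T(u)}(u)\neq0$ for all $u$.
\item Guess a sorted list $E$ of at most $2^r/\Lambda$ distinct points of $\{0,1\}^r$. Check by exact evaluation that for every $z\in E$, the integer $L(z)$ is nonzero and divisible by $p$.
\item For $z=(v,\omega)$ and $\theta\in\{0,1\}^Q$, define
\[M(z,\theta)=\prod_{i=1}^QR_{\theta_i}(\pi_{\omega,i}(v))^2,\qquad\theta(z)=\big(T(\pi_{\omega,1}(v)),\ldots,T(\pi_{\omega,Q}(v))\big).\]
Compute
\[\Psi=\sum_\omega\ \sum_{\theta:\,F_\omega(\theta)=0}\ \sum_vM((v,\omega),\theta)\qquad\text{and}\qquad\Psi_E=\sum_{z\in E}M(z,\theta(z)).\]
Accept if and only if $\Psi=\Psi_E$.
\end{enumerate}
Let $Z=\{z:L(z)\equiv0\bmod p\}$. By~\eqref{local}, a point $z=(v,\omega)$ lies in $Z$ exactly when $F_\omega(\theta(z))=0$.

\smallskip\emph{Soundness.} Suppose ${\cal N}$ accepts. Step~2 guarantees that $M(z,\theta(z))>0$ for every $z$, and Step~3 guarantees that $E\subseteq Z$. All the terms of $\Psi$ are nonnegative, so
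\[\Psi\ \geq\ \sum_{z\in Z}M(z,\theta(z))\ =\ \Psi_E+\sum_{z\in Z\setminus E}M(z,\theta(z)).\]
Thus $\Psi=\Psi_E$ forces $Z=E$. Outside $E$ the sum $L$ is nonzero modulo $p$, and on $E$ it is nonzero by Step~3.

\smallskip\emph{Completeness.} Suppose $L$ is nowhere zero and $T_L$ has a label pair of size $s$. Guess the least good prime $p$, an admissible label pair $(R_0,R_1)$ for $T_L$, and $E=Z$. Steps~2 and~3 succeed. Since $R_b(u)=0$ whenever $b\neq T(u)$, we have $M(z,\theta)=0$ for all $\theta\neq\theta(z)$. Hence $\Psi=\Psi_E$.

\smallskip\emph{Running time.} Steps~1 and~2 take time $2^rn^{O(1)-j/2}$. Step~3 and the computation of $\Psi_E$ take time $2^rn^{O(1)}/s$, by the choice of $\Lambda$. For fixed $\omega$ and $\theta$, the innermost sum in $\Psi$ is a Sum-Product of $2Q$ admissible sums on $r'$ variables. By Lemma~\ref{sumprod} and~\eqref{Qsmall}, computing $\Psi$ takes time
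\[2^{r-r'}\cdot2^Q\cdot2^{r'-(n/2)^\eps}s^{O(Q)}=2^{r-(n/2)^\eps+O(n^{\eps/2})}.\]
For large $n$ the total is therefore at most $2^rn^{c_1-j/2}$, where $c_1$ does not depend on $j$. Choosing $j\geq\max\{4,2(c_1+\gamma)\}$ completes the proof.
\end{proof}

\section{Conclusion}

The lower bounds for linear combinations of $\ACC\circ\THR$ circuits survive when only the zeros of the combination are prescribed. Our proof does not give a satisfiability algorithm for $\ETHR\circ\ETHR$. The certificate of Theorem~\ref{cert} is guaranteed to exist only when the table $T_L$ is itself easy, and this is enough for a lower bound.

Two questions stand out. First, does $\NP$ require $\ETHR\circ\ETHR$ circuits of size $n^k$ for every $k$? For our approach, one would need a table from which an entry can be recovered with a constant number of labels, even when $s=2^{\Omega(n)}$. Second, can zeros be replaced by signs, giving super-polynomial lower bounds for $\THR\circ\THR$? Our checks rely on wrong labels contributing exactly zero to a sum of squares, and we do not know a substitute for this when only signs are specified.

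\end{document}
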